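\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mi}{\mathrm i}
\DeclareMathOperator{\Ut}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
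\newcommand{\inner}[2]{\langle {#1},{#2}\rangle}

\title[Isospectral Einstein manifolds and symmetric spaces]{Isospectral Einstein manifolds and symmetric spaces with different local geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isospectral closed Einstein manifolds need not be locally isometric.
We give simply connected examples in dimension $9$ and in every dimension at least $11$, among them arbitrarily large families of Sasaki--Einstein manifolds and pairs of K\"ahler--Einstein Fano manifolds.
The same phenomenon occurs among compact symmetric spaces: for each $m\geq1$, the groups $\Ut(2m+1)$ and $\Sp(m)\times\SO(2m+2)$ carry isospectral bi-invariant metrics.
The tool is a two-variable generating function that records eigenvalues together with the weights of a circle action.
\end{abstract}

\maketitle

\section{Introduction}

Two closed Riemannian manifolds are \emph{isospectral} if their Laplace--Beltrami operators have the same eigenvalues with the same multiplicities.
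A basic problem of inverse spectral geometry is to decide when this forces them to be locally isometric.
In general it does not.
Gordon~\cite{Gordon93} found the first closed counterexamples and Schueth~\cite{Schueth99} the first simply connected ones.
There are now examples on spheres~\cite{Gordon01} and among normal homogeneous spaces~\cite{Sutton02,AYY}.

More rigidity is expected of distinguished metrics, above all of Einstein metrics and symmetric metrics, and several theorems point in that direction.
Constant curvature is audible in dimension at most five~\cite{Tanno}.
The spectra on forms of degree at most two detect the Einstein condition~\cite{Patodi}.
A family of mutually isospectral compact symmetric spaces is finite~\cite{GordonSutton}, and bi-invariant metrics are spectrally isolated among left-invariant metrics~\cite{GSS}; see \cite{LSS,LauretRodriguez} for further results of this kind.
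Many isospectral closed Einstein manifolds are known, from the flat, hyperbolic and spherical ones of Milnor, Vign\'eras and Ikeda \cite{Milnor,Vigneras,Ikeda} to the recent ones of Colantonio and Lauret~\cite{CL}.
In each of these pairs the two manifolds have the same universal cover.
Gordon and Szab\'o~\cite{GordonSzabo} showed that an Einstein or locally symmetric manifold can be isospectral to one with different local geometry, but their examples have boundary.

For closed manifolds this leaves the following problem: \emph{are isospectral Einstein manifolds locally isometric?}
To our knowledge it was not even known whether two simply connected Einstein manifolds can be isospectral without being isometric.
We answer the question in the negative.
We also answer in the negative the parallel question for compact symmetric spaces.

Our starting point is the work of Gutierrez, Lauret and Rossetti~\cite{GLR} on the Kohn Laplacian.
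They replace Ikeda's generating function of a spherical space form by a function of two variables, which keeps track of the weights of the Hopf action.
They observe that an equality between two such functions gives isospectrality for all Berger metrics at once.
We carry this idea to other manifolds with a circle action.
The refined function is unchanged when the weights change sign, and we exploit situations in which this symmetry can be applied to one part of the manifold only.
The freedom to vary the length of the orbits is then spent on solving the Einstein equation.
Comparing spectra weight by weight is also the principle behind the torus method \cite{Gordon01,Schueth99} and Kuwabara's isospectral connections~\cite{Kuwabara}.
The Einstein metrics themselves come from the constructions of Kobayashi~\cite{Kobayashi} and of Koiso and Sakane~\cite{KoisoSakane}.

Section~\ref{sec:prelim} defines the generating function and collects the geometric background.
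In Section~\ref{sec:product} we compute this function for the canonical circle bundle over a product of K\"ahler--Einstein manifolds (Theorem~\ref{thm:product}).
The formula does not change when the complex structure of one factor is reversed.

The curvature of the bundle does detect such a reversal, as we show in Section~\ref{sec:Sasaki}.
This yields our main result, Theorem~\ref{thm:main}: for $k\geq2$ and each odd $n\geq 4k+1$, there is a simply connected closed $n$-manifold with $2^{k-1}$ isospectral Sasaki--Einstein metrics, no two of them locally isometric.
Section~\ref{sec:Kahler} gives K\"ahler--Einstein examples (Theorem~\ref{thm:KE}).

In Section~\ref{sec:groups} the change of sign splits a determinant into two blocks.
It follows that $\Ut(2m+1)$ is isospectral to $\Sp(m)\times\SO(2m+2)$ (Theorem~\ref{thm:groups}).
Hence the spectrum of a bi-invariant metric determines neither the Lie algebra nor whether it is semisimple.

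We do not decide whether a closed Einstein manifold can be isospectral to a manifold that is not Einstein.
This and some other questions are stated where they arise.

\section{Preliminaries}\label{sec:prelim}

We begin with the generating function, then review circle bundles over K\"ahler--Einstein manifolds, and finally describe the varieties that will serve as bases.
Manifolds are connected, and Laplacians are nonnegative and act on complex-valued functions.
Two Riemannian manifolds are \emph{nowhere locally isometric} if no nonempty open subset of one is isometric to an open subset of the other.

\subsection{Circle actions and the generating function}

Let $\Ut(1)$ act isometrically on a closed Riemannian manifold $(M,g)$, and let $\xi$ be the vector field with flow $p\mapsto p\cdot e^{\mi s}$.
For $\lambda\geq0$ and $j\in\Z$, put
\[
\HH_{\lambda,j}=\{f\in C^\infty(M): \Delta f=\lambda f,\ \xi f=\mi jf\}.
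\]
The space $L^2(M)$ is the Hilbert sum of these subspaces.
We define
\begin{equation}\label{eq:F}
F_M(z,w)=\sum_{\lambda,j}\dim\HH_{\lambda,j}\,z^\lambda w^j,
\qquad 0<z<1,\quad w\in\Ut(1).
\end{equation}
The series converges absolutely, it determines the numbers $\dim\HH_{\lambda,j}$, and it tends to $1$ as $z\to0$.

On the round sphere $S^{2n-1}$ with the Hopf action, harmonic polynomials of bidegree $(p,q)$ have eigenvalue $(p+q)(p+q+2n-2)$ and weight $p-q$.
For spherical space forms, \eqref{eq:F} therefore carries the same information as the generating function of \cite{GLR}.

If the action is free and $\xi$ has constant length, let $g_t$ be the metric obtained by giving $\xi$ length $t>0$, without changing $\xi^\perp$ or the metric on it.
We call these the \emph{Berger metrics} of $M$.

\begin{proposition}\label{prop:F=>isosp}
If $F_M=F_{M'}$, then $M$ and $M'$ are isospectral.
If moreover both actions are free and $|\xi|=|\xi'|=1$, then $(M,g_t)$ and $(M',g'_t)$ are isospectral for all $t>0$, and so are $M/\Ut(1)$ and $M'/\Ut(1)$ with the quotient metrics.
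\end{proposition}

\begin{proof}
For the first claim, set $w=1$.
The volume density of $g_t$ is a constant multiple of that of $g$, and $|df|_{g_t}^2=|df|_g^2+(t^{-2}-1)|\xi f|^2$.
So the Laplacian of $g_t$ acts on $\HH_{\lambda,j}$ by the scalar $\lambda+(t^{-2}-1)j^2$.
Since all orbits have length $2\pi$, pulling back a function from $M/\Ut(1)$ multiplies both $\int|f|^2$ and $\int|df|^2$ by $2\pi$.
Thus $\lambda$ has multiplicity $\dim\HH_{\lambda,0}$ in the spectrum of the quotient.
\end{proof}

\subsection{Circle bundles over K\"ahler--Einstein manifolds}

In this paper a \emph{K\"ahler--Einstein manifold} is a compact simply connected K\"ahler manifold $(B,g,J)$ of positive dimension with $\Ric=g$.
Its K\"ahler form is denoted by $\omega$.
The \emph{conjugate} of $B$ is $\overline B=(B,g,-J)$, whose K\"ahler form is $-\omega$.

The canonical bundle $K_B$ inherits a Hermitian metric and a connection from $g$.
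Let $\pi:P_B\to B$ be its unit circle bundle and let $\theta$ be the real connection form, so that $\theta(\xi)=1$ and $d\theta=\pi^*\omega$.
The Berger metrics of $P_B$ are
\[
g_t=\pi^*g+t^2\theta^2,\qquad t>0.
\]
We recall their curvature from \cite[Ch.~9]{Besse} and \cite[Ch.~7]{BoyerGalicki}, identifying tangent vectors of $B$ with their horizontal lifts.
The metric $\frac{t^2}{4}g_t$ is Sasakian, so the curvature tensor of $g_t$ satisfies
\begin{equation}\label{eq:Sasaki}
R(X,Y)\xi=\tfrac{t^2}{4}\big(\inner{Y}{\xi}X-\inner{X}{\xi}Y\big)
\end{equation}
for all tangent vectors $X,Y$.
For horizontal $V,W,X$, O'Neill's formula reads
\begin{equation}\label{eq:ONeill}
\inner{R(V,X)X}{W}=\inner{R^B(V,X)X}{W}-\tfrac{3t^2}{4}\,\omega(V,X)\,\omega(W,X).
\end{equation}
If $d=\dim_\C B$, the Ricci endomorphism equals $1-t^2/2$ on $\xi^\perp$ and $d\,t^2/2$ on $\R\xi$.
Hence, as observed by Kobayashi~\cite{Kobayashi},
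\begin{equation}\label{eq:Einstein}
g_t\text{ is Einstein for } t^2=\frac{2}{d+1}.
\end{equation}

We will use two classical facts.
\begin{itemize}
\item[(E)] Einstein metrics are real analytic \cite[Thm.~5.26]{Besse}.
Consequently, an isometry between nonempty connected open subsets of two complete simply connected Einstein manifolds extends to a global isometry \cite[Ch.~VI, \S6]{KN}.
\item[(D)] A compact simply connected Riemannian manifold is a product of irreducible factors.
Every isometry between two such products is, after reordering, a product of isometries between the factors \cite[Ch.~IV, \S6 and Ch.~VI, \S3]{KN}.
\end{itemize}

\begin{lemma}\label{lem:deRham}
Let $B=Y_1\times\dots\times Y_r$ and $B'=Y_1'\times\dots\times Y_r'$ be products of K\"ahler--Einstein manifolds, each irreducible as a Riemannian manifold.
Let $f$ be an isometry between nonempty connected open subsets of $B$ and $B'$ with $f^*\omega'=\pm\omega$.
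Then, after reordering, either $Y_i'$ is biholomorphic to $Y_i$ for every $i$, or $Y_i'$ is biholomorphic to $\overline{Y_i}$ for every $i$.
\end{lemma}

\begin{proof}
By (E), $f$ extends to an isometry $B\to B'$.
The forms $f^*\omega'$ and $\omega$ are parallel, so $f^*\omega'=\pm\omega$ holds everywhere, with a constant sign.
Thus $f$ is holomorphic or antiholomorphic, and (D) gives the conclusion.
\end{proof}

\subsection{Intersections of two quadrics}

For $d\in\{2,3\}$ and $a\in\C\smallsetminus\{0,1,\dots,d+1\}$, let $Q^d_a\subset\PP^{d+2}$ be defined by
\[
\sum_{i=0}^{d+2}z_i^2=0,\qquad \sum_{i=0}^{d+1}i\,z_i^2+a\,z_{d+2}^2=0.
\]
This is a smooth complete intersection of complex dimension $d$, with canonical bundle $\OO(1-d)$.
It is simply connected by the Lefschetz theorem, which also gives $b_2(Q^3_a)=1$.
The surface $Q^2_a$ is a del Pezzo surface of degree four, so it has $b_2=6$ and contains lines.
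Conjugation of the coordinates identifies $\overline{Q^d_a}$ with $Q^d_{\bar a}$.

Every $Q^d_a$ admits a K\"ahler--Einstein metric.
This is due to Tian~\cite{Tian} for $d=2$, and to Arezzo, Ghigi and Pirola~\cite{AGP} for smooth intersections of two quadrics in general.
Such a metric is irreducible.
Indeed, its de Rham factors are compact simply connected K\"ahler manifolds, so a nontrivial splitting would give $b_2\geq2$ for $d=3$ and $b_2=2$ for $d=2$.

\begin{lemma}\label{lem:quadrics}
If $Q^d_a$ and $Q^d_b$ are biholomorphic, then $b\in\Q(a)$.
Moreover, $Q^d_a$ has no nonzero holomorphic vector field.
\end{lemma}

\begin{proof}
A biholomorphism preserves the canonical bundle.
It therefore preserves $\OO(1)$, because the Picard groups are torsion free.
Complete intersections are linearly normal, so it is the restriction of a projective transformation.
The quadrics containing $Q^d_a$ form the pencil
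\[
\sum_{i=0}^{d+1}(i-s)z_i^2+(a-s)z_{d+2}^2=0,\qquad s\in\PP^1,
\]
whose singular members are those with $s\in S_a:=\{0,1,\dots,d+1,a\}$.
We obtain a M\"obius transformation carrying $S_a$ onto $S_b$.
It sends three elements of $\Q(a)$ to $0,1,2$, so it is defined over $\Q(a)$.
Hence $b\in\Q(a)$.

An automorphism of $Q^d_a$ in the identity component fixes each singular member of the pencil, and therefore every member.
It also fixes the vertices of the singular members, which are the coordinate points.
So it is diagonal and preserves the quadric $\sum z_i^2=0$.
Only finitely many projective transformations have this property.
\end{proof}

We call $(a_1,\dots,a_k)\in\C^k$ \emph{generic} if $a_1,\bar a_1,\dots,a_k,\bar a_k$ are algebraically independent over $\Q$.
Almost every point of $\C^k$ is generic.
By Lemma~\ref{lem:quadrics}, for a generic point no two of the $2k$ manifolds $Q^d_{a_i}$, $\overline{Q^d_{a_i}}$ are biholomorphic.

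\section{A product formula for the generating function}\label{sec:product}

Here we express the generating function of $P_B$ in terms of the factors of $B$.
For a Hermitian line bundle $L$ with unitary connection over a closed Riemannian manifold, write $Z_L(z)=\sum z^\lambda$, where $\lambda$ runs with multiplicity over the spectrum of $\nabla^*\nabla$ on sections of $L$.

\begin{lemma}\label{lem:conjugation}
We have $Z_{L^{-1}}=Z_L$.
Over a Riemannian product, $Z_{L_1\boxtimes L_2}=Z_{L_1}Z_{L_2}$.
\end{lemma}

\begin{proof}
The Hermitian metric gives a parallel conjugate-linear isomorphism $L\to L^{-1}$.
It commutes with $\nabla^*\nabla$, whose eigenvalues are real, so it matches the eigenspaces.
The second identity follows by separation of variables.
\end{proof}

\begin{theorem}\label{thm:product}
Let $B=Y_1\times\dots\times Y_r$ be a product of K\"ahler--Einstein manifolds.
For every $t>0$,
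\begin{equation}\label{eq:product}
F_{(P_B,g_t)}(z,w)=\sum_{j\in\Z}z^{j^2/t^2}\,w^j\prod_{i=1}^r Z_{K_{Y_i}^{j}}(z).
\end{equation}
This function is unchanged when any subset of the factors $Y_i$ is replaced by their conjugates.
\end{theorem}

\begin{proof}
Functions $f$ on $P_B$ with $\xi f=\mi jf$ correspond to sections $\sigma$ of $K_B^{-j}$, and horizontal derivatives correspond to covariant derivatives.
Pointwise,
\[
|f|^2=|\sigma|^2,\qquad |df|_{g_t}^2=|\nabla\sigma|^2+\frac{j^2}{t^2}|\sigma|^2.
\]
The fibers have constant length, so the Laplacian acts on these functions as $\nabla^*\nabla+j^2/t^2$.
As a Hermitian bundle with connection, $K_B=K_{Y_1}\boxtimes\dots\boxtimes K_{Y_r}$.
Now \eqref{eq:product} follows from Lemma~\ref{lem:conjugation}.

The Riemannian manifolds underlying $Y_i$ and $\overline{Y_i}$ are the same, and $K_{\overline{Y_i}}=\overline{K_{Y_i}}\cong K_{Y_i}^{-1}$ as Hermitian bundles with connection.
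By Lemma~\ref{lem:conjugation} again, conjugating $Y_i$ does not change the $i$-th factor of any term of \eqref{eq:product}.
\end{proof}

\section{Large families of isospectral Sasaki--Einstein manifolds}\label{sec:Sasaki}

Conjugating a factor changes neither the Riemannian manifold $B$ nor the spectrum of $P_B$.
We now show that it can change the local geometry of $P_B$.
The first step is to recover the fibers from the curvature tensor.

\begin{proposition}\label{prop:local}
Let $B$ and $B'$ be products of $r\geq2$ irreducible K\"ahler--Einstein manifolds $Y_i$ and $Y_i'$, and let $t>0$.
Suppose that a nonempty open subset of $(P_B,g_t)$ is isometric to an open subset of $(P_{B'},g_t')$.
Then, after reordering, either $Y_i'$ is biholomorphic to $Y_i$ for every $i$, or $Y_i'$ is biholomorphic to $\overline{Y_i}$ for every $i$.
\end{proposition}

\begin{proof}
At a point of $P_B$, let $\mathcal N$ be the vector space of tangent vectors $V$ such that
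\[
R(X,Y)V=\tfrac{t^2}{4}\big(\inner{Y}{V}X-\inner{X}{V}Y\big)\qquad\text{for all }X,Y.
\]
We claim that $\mathcal N=\R\xi$.
We have $\xi\in\mathcal N$ by \eqref{eq:Sasaki}, so it suffices to rule out a nonzero horizontal $V\in\mathcal N$.
Let $W$ be a nonzero component of such a $V$ along one factor of $B$, and let $X$ be a unit vector tangent to another factor.
Since $V\in\mathcal N$ and $W\perp X$,
\[
\inner{R(V,X)X}{W}=\inner{R(X,W)V}{X}=\tfrac{t^2}{4}\inner{W}{V}=\tfrac{t^2}{4}|W|^2\neq0.
\]
But $X$ and $W$ are tangent to different factors, so $R^B(X,W)=0$ and $\omega(W,X)=0$.
Then the right-hand side of \eqref{eq:ONeill} vanishes.
This contradiction proves the claim, which also applies to $P_{B'}$.

Let $\phi$ be an isometry between connected open subsets.
By the claim, and since $|\xi|=|\xi'|=t$, we have $\phi_*\xi=\epsilon\xi'$ for a constant $\epsilon=\pm1$.
As $\theta=t^{-2}g_t(\xi,\cdot)$, it follows that $\phi^*\theta'=\epsilon\theta$.
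After shrinking its domain, $\phi$ descends to an isometry $f$ between connected open subsets of $B$ and $B'$.
Differentiating $\phi^*\theta'=\epsilon\theta$ gives $f^*\omega'=\epsilon\omega$, and Lemma~\ref{lem:deRham} applies.
\end{proof}

\begin{theorem}\label{thm:main}
Let $k\geq2$ and let $n\geq4k+1$ be odd.
There is a simply connected closed $n$-manifold carrying $2^{k-1}$ Sasaki--Einstein metrics that are mutually isospectral and pairwise nowhere locally isometric.
\end{theorem}

\begin{proof}
Write $n=4k+2l+1$.
Choose a generic $(a_1,\dots,a_k)\in\C^k$ and a K\"ahler--Einstein metric on each $Y_i^+:=Q^2_{a_i}$, and put $Y_i^-=\overline{Y_i^+}$.
For each of the $2^{k-1}$ sign vectors $\epsilon\in\{+,-\}^k$ with $\epsilon_1=+$, set
\[
B_\epsilon=Y_1^{\epsilon_1}\times\dots\times Y_k^{\epsilon_k}\times(\PP^1)^l,
\qquad
M_\epsilon=(P_{B_\epsilon},g_t),
\qquad t^2=\frac{2}{2k+l+1}.
\]
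Each $M_\epsilon$ has dimension $n$ and is Einstein by \eqref{eq:Einstein}.
Multiplying all the metrics by the same constant $t^2/4$ makes them Sasaki--Einstein.
They are mutually isospectral by Theorem~\ref{thm:product} and Proposition~\ref{prop:F=>isosp}.

No two of the surfaces $Y_i^\pm$ are biholomorphic.
If $M_\epsilon$ and $M_{\epsilon'}$ have isometric nonempty open subsets, Proposition~\ref{prop:local} therefore gives $\epsilon'=\pm\epsilon$.
Since $\epsilon_1=\epsilon_1'$, we get $\epsilon'=\epsilon$.

The base $B_\epsilon$ is simply connected, so $\pi_1(M_\epsilon)$ is the cokernel of the map $\pi_2(B_\epsilon)\to\Z$ given by $c_1(K_{B_\epsilon})$.
The canonical bundle has degree $-1$ on a line in $Y_1^+$.
Hence $M_\epsilon$ is simply connected.

Finally, $B_\epsilon$ is biholomorphic to $Q^2_{b_1}\times\dots\times Q^2_{b_k}\times(\PP^1)^l$ with $b_i\in\{a_i,\bar a_i\}$.
As $(b_1,\dots,b_k)$ ranges over the connected manifold $(\C\smallsetminus\{0,1,2,3\})^k$, the canonical circle bundles of these products are the fibers of a proper submersion.
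By Ehresmann's theorem all the $M_\epsilon$ are diffeomorphic.
\end{proof}

\begin{corollary}\label{cor:alldim}
For $n=9$ and for every $n\geq11$, there are simply connected closed Einstein $n$-manifolds that are isospectral and nowhere locally isometric.
\end{corollary}

\begin{proof}
For odd $n$, take $k=2$ in Theorem~\ref{thm:main}.
For even $n\geq12$, take such a pair $M,M'$ in dimension $n-3$, and a round $S^3$ with the same Einstein constant.
The products $M\times S^3$ and $M'\times S^3$ are Einstein and isospectral.
If they had isometric nonempty open subsets, they would be isometric by (E).
Then $M$ and $M'$ would be isometric by (D), which is not the case.
\end{proof}

\begin{example}
By the Lindemann--Weierstrass theorem, the pair $a=e+\mi e^{\sqrt2}$, $b=e^{\sqrt3}+\mi e^{\sqrt5}$ is generic.
With $t^2=2/5$, the canonical circle bundles over
\[
Q^2_a\times Q^2_b\qquad\text{and}\qquad Q^2_a\times \overline{Q^2_{b}}
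\]
are isospectral Einstein $9$-manifolds that are nowhere locally isometric.
\end{example}

\begin{remark}
Wolpert~\cite{Wolpert} proved that a generic closed hyperbolic surface is determined by its spectrum.
The Einstein metrics above behave in the opposite way: for almost every $(a_1,\dots,a_k)$, the manifold $M_\epsilon$ has at least $2^{k-1}-1$ isospectral partners within the same family.
\end{remark}

\begin{question}
Are isospectral closed Einstein manifolds locally isometric when the dimension is between $4$ and $8$, or when the Einstein constant is not positive?
\end{question}

\section{Isospectral K\"ahler--Einstein manifolds}\label{sec:Kahler}

The comparison in Theorem~\ref{thm:product} treats each weight and each factor separately.
It therefore survives when the length of the fiber and the sizes of the factors vary along an interval.
We use this to obtain K\"ahler examples.

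Let $Y_1,Y_2$ be threefolds of the form $Q^3_a$ or $\overline{Q^3_a}$, with K\"ahler--Einstein metrics $h_1,h_2$ and K\"ahler forms $\omega_1,\omega_2$.
Each $K_{Y_i}$ has a unique square root, to which we give the induced metric and connection.
Let $P$ be the unit circle bundle of
\[
L=K_{Y_1}^{1/2}\boxtimes K_{Y_2}^{-1/2}\longrightarrow Y_1\times Y_2.
\]
Its connection form satisfies $d\theta=\frac12(\omega_1-\omega_2)$, where we omit pullbacks.
For a positive function $\Theta$ on $(-1,1)$, consider on $(-1,1)\times P$ the metric
\begin{equation}\label{eq:Calabi}
g=\big(1+\tfrac x2\big)h_1+\big(1-\tfrac x2\big)h_2+\frac{dx^2}{\Theta(x)}+\Theta(x)\,\theta^2,
\end{equation}
and put $p(x)=(1-x^2/4)^3$.
We need the following standard properties of this ansatz \cite{KoisoSakane,HwangSinger}.
The metric $g$ is K\"ahler, and its K\"ahler form and Ricci form are respectively
\[
\omega_1+\omega_2+d(x\theta)
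\qquad\text{and}\qquad
\omega_1+\omega_2-\tfrac12\,d\Big(\frac{(p\Theta)'}{p}\,\theta\Big).
\]
If $\Theta$ is smooth on $[-1,1]$ with $\Theta(\pm1)=0$ and $\Theta'(\pm1)=\mp2$, then $g$ extends to a smooth K\"ahler metric on the $\PP^1$-bundle $\PP(\OO\oplus L)$.
The extension adds the two sections $\{x=\pm1\}$, which form the fixed set of the circle action.

The even function
\[
\Theta(x)=\frac{1}{p(x)}\int_x^1 2s\,p(s)\,ds
\]
satisfies these conditions and the equation $(p\Theta)'=-2xp$.
With this choice, $\PP(\OO\oplus L)$ is a K\"ahler--Einstein manifold of the type found by Koiso and Sakane.
We denote it by $X(Y_1,Y_2)$.
Its real dimension is $14$.

\begin{theorem}\label{thm:KE}
Let $(a,b)\in\C^2$ be generic, $Y_1=Q^3_a$ and $Y_2=Q^3_b$.
The K\"ahler--Einstein Fano manifolds $X=X(Y_1,Y_2)$ and $X'=X(Y_1,\overline{Y_2})$ are isospectral and nowhere locally isometric.
\end{theorem}

\begin{proof}
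As in the proof of Theorem~\ref{thm:product}, $L^2(P)$ is the Hilbert sum of finite-dimensional spaces $\mathcal E(j,\lambda_1,\lambda_2)$.
Here $\mathcal E(j,\lambda_1,\lambda_2)$ is the tensor product of the $\lambda_1$-eigenspace of $\nabla^*\nabla$ on $K_{Y_1}^{-j/2}$ with the $\lambda_2$-eigenspace on $K_{Y_2}^{j/2}$.
For the circle bundle $P'$ used to build $X'$, the second line bundle is replaced by its inverse.
By Lemma~\ref{lem:conjugation}, there is a unitary map $T:L^2(P)\to L^2(P')$ taking each $\mathcal E(j,\lambda_1,\lambda_2)$ onto $\mathcal E'(j,\lambda_1,\lambda_2)$.
It intertwines the Laplacians of the metrics $h_1+h_2+\theta^2$ and $h_1+h_2+\theta'^2$, so it preserves all Sobolev spaces.
Hence $1\otimes T$ maps $C_c^\infty((-1,1)\times P)$ onto $C_c^\infty((-1,1)\times P')$.

Let $u=f(x)\varphi$, with $\varphi$ a unit vector in $\mathcal E(j,\lambda_1,\lambda_2)$.
From \eqref{eq:Calabi} we get $\int_X|u|^2=\int_{-1}^1|f|^2p\,dx$ and
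\[
\int_X|du|^2=\int_{-1}^1\bigg(\Theta|f'|^2+\Big(\frac{j^2}{\Theta}+\frac{\lambda_1}{1+x/2}+\frac{\lambda_2}{1-x/2}\Big)|f|^2\bigg)p\,dx.
\]
Terms coming from orthogonal $\varphi$'s are orthogonal for both quadratic forms, and the same formulas hold on $X'$.
So $1\otimes T$ preserves the $L^2$ norm and the energy.
The sections $\{x=\pm1\}$ have real codimension two, so smooth functions vanishing near them are dense in $H^1$.
By the min-max principle, $X$ and $X'$ are isospectral.

Next we determine the Killing fields of $X$.
The projection to $B=Y_1\times Y_2$ gives an exact sequence
\[
0\to H^0(B,\OO\oplus L\oplus L^{-1})\to H^0(X,TX)\to H^0(B,TB).
\]
The last space vanishes by Lemma~\ref{lem:quadrics}.
Each of $L$ and $L^{-1}$ is negative along one factor of $B$, so neither has a nonzero section.
Thus the real holomorphic vector fields on $X$ are spanned by $\xi$ and $J\xi$.
Killing fields on a compact K\"ahler manifold are holomorphic.
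The field $J\xi=\pm\operatorname{grad}x$ is not Killing, since a Killing gradient is parallel and this one has zeros.
So the Killing fields of $X$ are the multiples of $\xi$, and likewise for $X'$.

Suppose that $X$ and $X'$ have isometric nonempty open subsets.
By (E) there is an isometry $\phi:X\to X'$.
Both $\xi$ and $\xi'$ generate flows of least period $2\pi$, so $\phi_*\xi=\pm\xi'$.
The distance from a point to $\{x=\pm1\}$ is $\big|\int_x^{\pm1}\Theta^{-1/2}\big|$.
Since $\Theta$ is even, $\{x=0\}$ is the set of points equidistant from the two components of the zero set of $\xi$.
Therefore $\phi$ maps this hypersurface onto the corresponding one in $X'$, and there $\phi^*\theta'=\pm\theta$.
Passing to the quotient by the circle, we obtain an isometry of $(Y_1\times Y_2,h_1+h_2)$ that pulls $\omega_1+\omega_2$ back to $\pm(\omega_1-\omega_2)$.
Apply Lemma~\ref{lem:deRham} to $Y_1\times\overline{Y_2}$ and $Y_1\times Y_2$.
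Up to order and biholomorphism, the pair $(Y_1,Y_2)$ must be $(Y_1,\overline{Y_2})$ or $(\overline{Y_1},Y_2)$.
This is impossible because $(a,b)$ is generic.
\end{proof}

Taking products with copies of $\PP^1$ and arguing as in Corollary~\ref{cor:alldim}, we obtain K\"ahler--Einstein examples in every even dimension $n\geq14$.

\section{Isospectral compact Lie groups with different Lie algebras}\label{sec:groups}

We turn to symmetric spaces.
Fix $m\geq1$.
Give $\Ut(2m+1)$ the bi-invariant metric defined by $-\tr(XY)$.
Give $\SO(2m+2)$ and $\Sp(m)\subset\Ut(2m)$ the bi-invariant metrics defined by $-\frac12\tr(XY)$.
For $w\in\Ut(1)$, let $\gamma_w$ denote $\diag(1,\dots,1,w)$ in $\Ut(2m+1)$, and the rotation by $\arg w$ of the last coordinate plane in $\SO(2m+2)$.
The circle acts on these two groups by right multiplication by $\gamma_w$, and trivially on $\Sp(m)$.
On $\Ut(2m+1)$ and on $\Sp(m)\times\SO(2m+2)$ the action is free and $|\xi|=1$.

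\begin{theorem}\label{thm:groups}
For every $m\geq1$,
\[
F_{\Ut(2m+1)}(z,w)=F_{\Sp(m)\times\SO(2m+2)}(z,w).
\]
In particular, the compact symmetric spaces $\Ut(2m+1)$ and $\Sp(m)\times\SO(2m+2)$ are isospectral.
They are nowhere locally isometric.
\end{theorem}

Two earlier appearances of these groups should be mentioned.
An, Yu and Yu~\cite{AYY} proved, by factoring a determinant, that they have the same dimension datum as subgroups of $\SU(4m+2)$, and deduced that the two quotients of $\SU(4m+2)$ are isospectral.
Also, the heat trace of a compact group is the partition function of Yang--Mills theory on the $2$-sphere.
For the classical groups, its expression through moments of a discrete Gaussian weight is well known in that context, with the even and odd parts belonging to the orthogonal and symplectic groups; see \cite{FMS}.
The case $w=1$ of our identity can be extracted from those formulas, but we have not seen its consequence for isospectrality noted.

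Let $G$ be one of the three groups and let $N$ be its rank.
With our metrics, the standard coordinates on the weight lattice $\Z^N$ are orthonormal.
We label an irreducible representation $V_x$ by $x=\Lambda+\rho\in\Z^N$, where $\Lambda$ is its highest weight and
\[
\rho=
\begin{cases}
(m,m-1,\dots,-m)&\text{for }\Ut(2m+1),\\
(m,m-1,\dots,0)&\text{for }\SO(2m+2),\\
(m,m-1,\dots,1)&\text{for }\Sp(m).
\end{cases}
\]
Then $x$ runs over the points of $\Z^N$ in the open positive Weyl chamber.
If $\chi_x$ is the character of $V_x$, the Peter--Weyl theorem gives
\begin{equation}\label{eq:PeterWeyl}
F_G(z,w)=\sum_x\dim V_x\;\chi_x(\gamma_w)\,z^{|x|^2-|\rho|^2},
\end{equation}
where $\gamma_w$ is the identity in the case of $\Sp(m)$.

For functions $f_1,\dots,f_N$ on $\Z$, write $[f_1,\dots,f_N](x)=\det\big(f_j(x_i)\big)$.
Put
\[
e_j(s)=s^j,\qquad u_w(s)=w^s,\qquad v_w(s)=\tfrac12(w^s+w^{-s}).
\]

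\begin{lemma}\label{lem:Weyl}
For all but finitely many $w$, the numbers $\dim V_x$ and $\chi_x(\gamma_w)$ equal $D(x)/D(\rho)$, where $D$ is the determinant in the following table.
\[
\begin{array}{lll}
G&\dim V_x&\chi_x(\gamma_w)\\ \hline
\rule{0pt}{14pt}
\Ut(2m+1)&[e_0,e_1,\dots,e_{2m}]&[e_0,e_1,\dots,e_{2m-1},u_w]\\
\SO(2m+2)&[e_0,e_2,\dots,e_{2m}]&[e_0,e_2,\dots,e_{2m-2},v_w]\\
\Sp(m)&[e_1,e_3,\dots,e_{2m-1}]&[e_1,e_3,\dots,e_{2m-1}]
\end{array}
\]
\end{lemma}

\begin{proof}
The middle column and the last row are Weyl's dimension formula, written with Vandermonde determinants.
For each of the two remaining entries, $D(\rho)$ is a Laurent polynomial in $w$ whose coefficient of $w^m$ is a nonzero multiple of a nonzero Vandermonde determinant.
We exclude its finitely many zeros, as well as $w=1$.

For $\Ut(2m+1)$, Weyl's character formula says that the value of $\chi_x$ at $\diag(t_0,\dots,t_{2m})$ is $\det(t_j^{x_i})/\det(t_j^{\rho_i})$.
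Take $t_j=e^{\mi j\varepsilon}$ for $j<2m$ and $t_{2m}=w$.
The same column operations in the numerator and the denominator replace the function $s\mapsto e^{\mi j\varepsilon s}$ by
\[
s\mapsto\Big(\frac{e^{\mi\varepsilon s}-1}{\mi\varepsilon}\Big)^j,\qquad 0\leq j<2m.
\]
This tends to $e_j$ as $\varepsilon\to0$, which gives the first row.

For $\SO(2m+2)$, the value of $\chi_x$ at the element of the maximal torus with rotation angles $\phi_0,\dots,\phi_m$ is
\[
\frac{\det(\cos x_i\phi_j)+\det(\mi\sin x_i\phi_j)}{\det(\cos\rho_i\phi_j)}.
\]
Take $\phi_j=j\varepsilon$ for $j<m$ and $\phi_m=\arg w$.
The determinant of sines vanishes because $\phi_0=0$.
Since $\cos(j\varepsilon s)$ is a polynomial of degree $j$ in $\cos(\varepsilon s)$, column operations replace it by $\big((2-2\cos\varepsilon s)/\varepsilon^2\big)^j$.
This tends to $e_{2j}(s)$, which gives the second row.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
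For functions on $\Z$ of polynomial growth, put
\[
(f,g)=\sum_{s\in\Z}f(s)g(s)z^{s^2}.
\]
The Cauchy--Binet formula gives
\begin{equation}\label{eq:CauchyBinet}
\sum_{x\in\Z^N}[f_1,\dots,f_N](x)\,[g_1,\dots,g_N](x)\,z^{|x|^2}=N!\,\det\big((f_i,g_j)\big).
\end{equation}
Fix $w$ as in Lemma~\ref{lem:Weyl}.
In each row of the table, the product of the two determinants is invariant under the Weyl group and vanishes on the walls of the chambers.
So the sum in \eqref{eq:PeterWeyl} may be extended to $\Z^N$ at the cost of a constant factor.
By \eqref{eq:CauchyBinet},
\begin{equation}\label{eq:determinant}
F_G(z,w)=c_G(w)\,z^{-|\rho|^2}\det A_G,
\end{equation}
where $c_G(w)\neq0$ does not depend on $z$.
Here $A_G$ is the matrix of pairings $(f_i,g_j)$, with the $f_i$ taken from the middle column of the table and the $g_j$ from the last one.

An even function and an odd function pair to zero, and $(e_{2i},u_w)=(e_{2i},v_w)$.
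In $A_{\Ut(2m+1)}$, order the rows as $e_0,e_2,\dots,e_{2m}$ followed by $e_1,e_3,\dots,e_{2m-1}$.
Order the columns as $e_0,e_2,\dots,e_{2m-2},u_w$ followed by $e_1,e_3,\dots,e_{2m-1}$.
The matrix becomes
\[
\begin{pmatrix}A_{\SO(2m+2)}&0\\ *&A_{\Sp(m)}\end{pmatrix}.
\]
Moreover, $|\rho|^2$ equals $1^2+\dots+m^2$ for $\SO(2m+2)$ and for $\Sp(m)$, and twice that number for $\Ut(2m+1)$.
Hence \eqref{eq:determinant} yields
\[
F_{\Ut(2m+1)}(z,w)=c(w)\,F_{\Sp(m)}(z,w)\,F_{\SO(2m+2)}(z,w)
\]
with $c(w)$ independent of $z$.
Letting $z\to0$ shows that $c(w)=1$.
The right-hand side is then the generating function of the product group, and the identity extends to every $w$ by continuity.

The Ricci tensor of a bi-invariant metric is $-\frac14$ times the Killing form.
Its eigenvalues are $m+1$ on $\Sp(m)$ and $m$ on $\SO(2m+2)$, whereas on $\Ut(2m+1)$ they are $m+\frac12$ and $0$.
So the two spaces are nowhere locally isometric.
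\end{proof}

\begin{example}
For $m=1$ and $w=1$, the first terms are
\begin{align*}
F_{\Sp(1)}&=1+4z^3+9z^8+\cdots,\\
F_{\SO(4)}&=1+16z^3+18z^4+81z^8+\cdots,\\
F_{\Ut(3)}&=1+20z^3+18z^4+64z^6+72z^7+90z^8+\cdots.
\end{align*}
\end{example}

The second variable gives more than the isospectrality of the groups.
By Proposition~\ref{prop:F=>isosp}, the two groups remain isospectral for all their Berger metrics, and the same holds for their quotients by the circle.

\begin{corollary}
For every $m\geq1$, a left-invariant metric on $\SU(2m+1)$ is isospectral to the Riemannian product $\Sp(m)\times\big(\SO(2m+2)/\SO(2)\big)$.
Both manifolds are simply connected, and they are not homotopy equivalent.
\end{corollary}

\begin{proof}
The group $\SU(2m+1)$ acts isometrically and simply transitively on $\Ut(2m+1)/\Ut(1)$, so the first assertion follows from Theorem~\ref{thm:groups} and Proposition~\ref{prop:F=>isosp}.
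The map $\pi_1(\SO(2))\to\pi_1(\SO(2m+2))\cong\Z/2\Z$ is onto.
Hence $\SO(2m+2)/\SO(2)$ is simply connected with $\pi_2\cong\Z$, while $\pi_2(\SU(2m+1))=0$.
\end{proof}

For $m=1$ these manifolds are $\SU(3)$ and $S^3\times S^3\times S^2$, of dimension $8$.
The smallest pair in \cite{AYY} has dimension $26$.

The ratio between the two Ricci eigenvalues of $\Sp(m)\times\SO(2m+2)$ is $1+1/m$.
Thus a closed manifold can have positive Ricci curvature, pinched as closely as we wish, and still be isospectral to a manifold with infinite fundamental group.
Our method does not reach the limiting case.

\begin{question}
Can a closed Einstein manifold be isospectral to a closed manifold that is not Einstein?
\end{question}

\end{document}
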